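\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
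\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\sn}{sn}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title{The average size of $2$-torsion in class groups of quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the average size of the $2$-torsion in the class groups and narrow class groups of $S_4$-quartic fields of each signature, ordered by discriminant. Since $2$ divides the degree, the Cohen-Lenstra-Martinet conjectures make no prediction for these averages. We prove a formula that accounts exactly for the effect of genus theory, and deduce the quartic case of a conjecture of Breen. In order to count unramified quadratic extensions of quartic fields, we relate them to rank $3$ sublattices of ternary quadratic spaces over auxiliary quadratic fields. We then count these sublattices using the equidistribution of periodic orbits in the space of lattices of rank $6$.
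\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine, unconditionally, the average size of the $2$-torsion in the class groups of quartic fields. The Cohen-Lenstra-Martinet conjectures \cite{CL84,CM90} describe the $p$-parts of class groups at the so-called good primes. Wang and Wood \cite{WW21} found the moments that these conjectures predict and worked out what they say about non-Galois fields. They also showed that a prime dividing the degree is never good \cite[Section 7]{WW21}, so the $2$-parts of class groups of quartic fields are beyond the reach of the conjectures.

A quartic field is \emph{$S_4$-quartic} if its Galois closure has group $S_4$. Put
\[
\delta_p=\frac{p+1}{p^3+p^2+2p+1},\qquad \kappa=\prod_p(1+\delta_p),\qquad \kappa'=\frac{65}{68}\prod_{p>2}\big(1+(-1)^{(p-1)/2}\delta_p\big),
\]
so that $\kappa\approx1.402$ and $\kappa'\approx 0.879$.

\begin{theorem}[Averages]\label{T:main}
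When $S_4$-quartic fields $K$ of signature $(r_1,r_2)$ are ordered by absolute discriminant, the average sizes of $\Cl_K[2]$ and $\Cl_K^+[2]$ exist and are as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
(r_1,r_2)&\Cl_K[2]&\Cl_K^+[2]\\ \hline
(4,0)&\frac{37}{64}\kappa+\frac12\kappa'\approx1.25&\frac{61}{32}\kappa\approx 2.67\\
(2,1)&\frac{45}{64}\kappa+\frac12\kappa'\approx1.43&\frac{45}{32}\kappa\approx 1.97\\
(0,2)&\frac{45}{32}\kappa\approx1.97&\frac{45}{32}\kappa\approx 1.97
\end{array}
\]
\end{theorem}

For $S_n$-fields ordered by discriminant, the corresponding results in the literature are those of Davenport and Heilbronn \cite{DH71} on $3$-torsion for $n=2$ and of Bhargava \cite{Bh05} on $2$-torsion for $n=3$. (See also \cite{FK07,Sm17} for the $2$-part when $n=2$, and \cite{LOWW} for $3$-torsion in $2$-extensions.) For quartic fields there is the pointwise bound $O(|D_K|^{0.279})$ of \cite{BSTTTZ}. The work closest to ours is that of Siad \cite{Si20}, who treated monogenised fields of even degree ordered by height. He proved upper bounds for the averages, which are equalities conditionally on a tail estimate.

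The constants in Theorem~\ref{T:main} come from a simple formula. As in \cite{Si20}, a prime $p$ is \emph{evenly ramified} in $K$ if $p\cO_K$ is the square of an ideal. Let $\omega(K)$ be the number of such primes. Let $\gen(K)$ be the number of $\Delta\in\Q^\times/\Q^{\times2}$ for which $K(\sqrt\Delta)/K$ is unramified at all places, and define $\gen^+(K)$ in the same way with only the finite places. By a \emph{family} we mean a non-empty set of $S_4$-quartic fields given by fixing the signature, imposing conditions on $K\otimes\Q_p$ at finitely many primes, and forbidding even ramification at an arbitrary set of other primes. We write $\E$ for the average over a family, ordered by absolute discriminant.

\begin{theorem}[The effect of genus theory]\label{T:family}
In every family the following averages exist and satisfy
\[
\E\big(|\Cl_K[2]|\big)=\E\big(\gen(K)\big)+2^{1-r_1-r_2}\,\E\big(2^{\omega(K)}\big)
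\]
and, if $r_1>0$,
\[
\E\big(|\Cl^+_K[2]|\big)=\E\big(\gen^+(K)\big)+2^{-r_2}\,\E\big(2^{\omega(K)}\big).
\]
\end{theorem}

So each evenly ramified prime doubles the expected number of unramified quadratic extensions that do \emph{not} come from $\Q$. When there are no such primes, we obtain the case $n=4$ of a conjecture of Breen \cite[Section 1.3]{Br21} on $S_n$-fields of even degree. The first value below agrees with the one conjectured in odd degree \cite{CM90,Ma10}.

\begin{corollary}[Breen's conjecture in degree $4$]\label{C:Breen}
Among $S_4$-quartic fields of signature $(r_1,r_2)$ with no evenly ramified prime, the average size of $\Cl_K[2]$ is $1+2^{1-r_1-r_2}$. If $r_1>0$, the average size of $\Cl^+_K[2]$ is $1+2^{-r_2}$.
\end{corollary}

The fields in Corollary~\ref{C:Breen} have density $\prod_p(1-\delta_p)>0.68$. Since $|\Cl_K[2]|\geq2$ when the class number is even, Theorem~\ref{T:main} and Corollary~\ref{C:Breen} give the following.

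\begin{corollary}
At least $74\%$, $57\%$, and $34\%$ of the $S_4$-quartic fields of signature $(4,0)$, $(2,1)$, and $(0,2)$, respectively, have odd class number.
\end{corollary}

We now describe the proof. It goes back to Heilbronn \cite{He71} that $\Cl_K[2]$ is related to the cubic resolvent field $L$ of $K$. In Section~\ref{S:unram}, we describe $K$ by a Selmer class $\alpha$ of $L$, and an unramified quadratic extension of $K$ by a second class $\beta$ together with a lift of $\beta$ to a larger Galois module. The classes $\alpha$ and $\beta$ correspond to two pencils of conics $P$ and $P'$ with the same determinant. Thus we have to count solutions of four cubic equations in $24$ variables, rather than lattice points in a vector space.

In Section~\ref{S:space}, we fix the restriction $M$ of $P'$ to a plane. Its determinant defines a quadratic algebra $F$, and the solutions with this $M$ become triples of vectors in a ternary quadratic space $U$ over $F$, with no equations left. We show that the lifts of $\beta$ correspond to spin structures on $U$. The number of solutions is then an integral over a periodic orbit of $\SO(U)$ in the space of lattices of rank $6$. A typical lattice in the orbit contributes only a bounded number of solutions, so lattice point counting gives only upper bounds, which we prove in Section~\ref{S:upper}. In Section~\ref{S:equi}, we show that the orbits equidistribute, and in Section~\ref{S:count} we complete the count. We use the theorems of Ratner and of Mozes and Shah, and so we obtain no error term.

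Ratner's theorem was applied to representations of quadratic forms by Ellenberg and Venkatesh \cite{EV08}, and homogeneous dynamics was applied to class groups in a thin family of cubic fields by Shankar, Siad, and Swaminathan \cite{SSS25}. Pairs of Selmer classes of monogenised cubic fields were studied by Bhargava, Shankar, and Swaminathan \cite{BSS25}, with a different parametrization.

\section{Notation}\label{S:not}

We write $D_K$ for the discriminant of $K$, $\omega(n)$ for the number of prime factors of $n$, and $w$ for a place of $\Q$. Throughout, $\Sigma$ is a finite set of primes containing $2$ and $3$. A cohomology class is \emph{unramified} at $p$ if it is trivial on inertia.

\begin{definition}
A \emph{pencil} is a matrix $P(t)=tA+B$ with $A,B$ symmetric of size $n$. We view $t$ as a coordinate on $\PP^1$, so $\GL_2\times\GL_n$ acts on pencils and $\det P$ is a binary form of degree $n$. Let $\cV$ and $\cW$ be the spaces of pencils with $n=3$ and $n=2$. A pencil is \emph{nondegenerate} if its determinant has $n$ distinct roots.
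\end{definition}

Let $k$ be a field of characteristic $0$ and let $P\in\cV(k)$ be nondegenerate, with $f=\det P$. Let $L=k[\vartheta]$ be the cubic algebra generated by a root of $f$. The conics $P(t)$ have four common points $\cB=\{p_1,\dots,p_4\}$, which define a quartic algebra $K$ with cubic resolvent $L$. Let $\vartheta_{ij}$ be the root of $f$ whose conic contains the line $p_ip_j$.

\begin{definition}
Let $W=\F_2^{\cB}$, let $W_0\subset W$ be the vectors with sum $0$, and let $V=W_0/\langle(1,1,1,1)\rangle$.
\end{definition}

Sending $\epsilon\in W_0$ to $\vartheta_{ij}\mapsto\epsilon_i+\epsilon_j$ identifies $V$ with the functions of sum $0$ on the roots of $f$. So $V$ depends only on $f$, and
\[
H^1(k,W)=K^\times/K^{\times2},\qquad H^1(k,V)=\ker\big(\Nm:L^\times/L^{\times2}\to k^\times/k^{\times2}\big).
\]
Two elements of $H^1(k,V)$ whose ratio comes from $k^\times$ are equal, as $L$ has odd degree. For a cubic field $L$, let $\Sel_\Sigma(L)\subset H^1(\Q,V)$ be the classes unramified outside $\Sigma$.

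A cubic form over $\Z_p$ is \emph{maximal} if its cubic ring is maximal. This fails exactly when $f\equiv0\pmod p$, or $f$ has a multiple root modulo $p$ at which its value is divisible by $p^2$. In particular, if $P\in\cV(\Z_p)$ has maximal determinant, then $P(t)$ has rank at least $2$ for all $t\in\PP^1(\overline\F_p)$. We use the following known facts.

\begin{itemize}
\item[(F1)] (\cite{Bh04a,Wo14}) The $\SL_3(k)$-orbits of pencils with determinant $f$ correspond to $H^1(k,V)$, and the stabilizers are $H^0(k,V)$. The \emph{class} $\alpha$ of $P$ is that of the $V$-torsor $\cB$. If $q$ is the determinant of the restriction of $P$ to a plane, then $-q(\vartheta)=\alpha y^2$, where $y\in L$ depends linearly and bijectively on the Pl\"ucker vector of the plane.
\item[(F2)] (\cite{Bh04a,Wo14}) Let $p$ be odd and $f$ maximal over $\Z_p$. The $\SL_3(\Z_p)$-orbits in $\cV(\Z_p)$ with determinant $f$ correspond to the unramified classes, and their stabilizers in $\SL_3(\Q_p)$ lie in $\SL_3(\Z_p)$.
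\item[(F3)] (\cite{Bh04b}) The $\GL_2(\Z)\times\SL_3(\Z)$-orbits of pairs of integral ternary quadratic forms correspond to quartic rings with a cubic resolvent ring, preserving discriminants. The number of resolvents of a quartic ring of content $c$ is the sum of the divisors of $c$. When the resolvent form is primitive, the quartic ring is the ring of functions on the intersection of the two conics \cite{Wo11}.
\item[(F4)] (\cite{Bh05}) The number of $S_4$-quartic fields with $|D_K|\le X$, given signature, given completions at $\Sigma$, and no even ramification outside $\Sigma$, is asymptotic to the volume of a fundamental domain for the corresponding real pencils of discriminant at most $X$, times the product of the $p$-adic densities. Among all $S_4$-quartic fields of a given signature, the algebras $K\otimes\Q_p$ are independent, and an algebra $E$ occurs with probability proportional to its \emph{mass} $|\disc E|_p/|\Aut E|$.
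\end{itemize}

Over a local field, $\SL_3$ acts properly on the nondegenerate pencils. For any compact set of separable cubic forms, some compact set of pencils meets every orbit above it.

\section{Unramified quadratic extensions of quartic fields}\label{S:unram}

In this section, we reduce the results of the introduction to a count of Selmer elements. We treat the class group and the narrow class group together.

Let $K$ be $S_4$-quartic, with class $\alpha\in H^1(\Q,V)$. A prime $p\geq5$ is evenly ramified exactly when a generator of inertia has no fixed point on $\cB$, that is, when $\alpha$ is ramified at $p$. Comparing cycle types, $D_K/D_L$ has valuation $2$ at these primes and $0$ at the other primes $p\ge5$.

\begin{definition}
Let $\cL_w\subset H^1(\Q_w,W_0)$ be the preimage of the classes $x\in H^1(\Q_w,W)$ for which $\sqrt x$ generates an unramified extension of $K\otimes\Q_w$. In the narrow case we instead take $\cL_\infty=H^1(\R,W_0)$. Let $\Sel(K)$ be the group of $\xi\in H^1(\Q,W_0)$ that lie in every $\cL_w$. We call $\xi$ \emph{generic} if its image $\beta\in H^1(\Q,V)$ is neither $0$ nor $\alpha$. Put $\rho_w=|\cL_w|/|H^0(\Q_w,W_0)|$.
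\end{definition}

\begin{lemma}\label{L:sel}
\textup{(i)} The number of generic elements of $\Sel(K)$ is $2(|\Cl_K[2]|-\gen(K))$, or $2(|\Cl^+_K[2]|-\gen^+(K))$ in the narrow case.

\textup{(ii)} We have $\rho_p=2$ if $p$ is evenly ramified, and $\rho_p=1$ otherwise. We have $\rho_\infty=2^{1-r_1-r_2}$, except that $\rho_\infty=2^{-r_2}$ in the narrow case with $r_1>0$.

\textup{(iii)} If $p\geq5$ is not evenly ramified, then $\cL_p$ is the group of unramified classes, and it maps onto the unramified classes of $H^1(\Q_p,V)$.
\end{lemma}

\begin{proof}
(i) By class field theory, we are counting $x\in K^\times/K^{\times2}$ with $K(\sqrt x)/K$ unramified. The norm of such an $x$ is unramified at all finite primes, hence trivial, so $x$ lifts to $H^1(\Q,W_0)$. As $\cB$ has no Galois stable subset of odd size, there are two lifts. They differ by the torsor of odd subsets of $\cB$, whose image in $H^1(\Q,V)$ is $\alpha$. So the lifts are generic exactly when $x$ does not come from $\Q^\times$. Finally, $\Q^\times/\Q^{\times2}$ injects into $K^\times/K^{\times2}$.

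(ii) Suppose $K$ has $j$ places over $w$. If one has odd local degree, then $|H^0(W_0)|=2^{j-1}$ and $H^1(W_0)\to H^1(W)$ is injective. If not, $|H^0(W_0)|=2^j$ and the kernel has order $2$. In both cases $\rho_w$ is $2^{1-j}$ times the number of permitted $x$ of trivial norm. At a prime there are $2^j$ unramified $x$. The corestriction of the unramified quadratic character of a completion of $K$ is trivial exactly when its ramification index is even, which gives $\rho_p$. At $\infty$ there is one permitted $x$, or $2^{r_1-1}$ of trivial norm in the narrow case with $r_1>0$.

(iii) Inertia fixes a point of $\cB$, so as modules for inertia $W=W_0\oplus\F_2$ and $W_0=\F_2\oplus V$. The claims follow, since $\widehat\Z$ has cohomological dimension $1$.
\end{proof}

The following is proved in Section~\ref{S:count}.

\begin{theorem}\label{T:count}
Let $\cK(X)$ be the set of $S_4$-quartic fields with $|D_K|\leq X$, a given signature, given completions at $\Sigma$, and no evenly ramified prime outside $\Sigma$. Let $\rho=\prod_w\rho_w$. Then
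\[
\#\{(K,\xi): K\in\cK(X),\ \xi\in\Sel(K)\text{ generic}\}\sim 2\rho\,|\cK(X)|.
\]
\end{theorem}

We also need the bound
\begin{equation}\label{E:second}
\sum_{|D_L|\leq X}|\Sel_\Sigma(L)|^2\ll_\Sigma X
\end{equation}
for the sum over cubic fields, which is proved in Section~\ref{S:upper}.

\begin{proof}[Proof of Theorem~\ref{T:family}]
Consider the $K$ for which the product of the evenly ramified primes $p\ge5$ is $n$. Then $|D_L|\ll|D_K|/n^2$. The class $\alpha$ and the image of $\Sel(K)$ are unramified outside $6n$, and there are at most $4^{\omega(n)}|\Sel_{\{2,3\}}(L)|$ such classes. Also $\gen^+(K)\ll2^{\omega(n)}$. So by \eqref{E:second}, the sum of $2^{\omega(K)}|\Cl_K^+[2]|$ over these $K$ with $|D_K|\le X$ is $O(64^{\omega(n)}X/n^2)$.

Hence, if $\Sigma$ is large, the fields evenly ramified at a prime outside $\Sigma$ contribute arbitrarily little to each average in the theorem. The other fields form a finite union of sets $\cK(X)$. On each of these, $\gen$, $\gen^+$, and $\omega$ are constant, and the formula follows from Theorem~\ref{T:count} and Lemma~\ref{L:sel}.
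\end{proof}

If $\Delta$ is a fundamental discriminant and $K(\sqrt\Delta)/K$ is unramified above a prime $p\mid\Delta$, then $p$ is evenly ramified. This gives Corollary~\ref{C:Breen}.

\begin{proof}[Proof of Theorem~\ref{T:main}]
By the mass formula \cite{Bh07}, the quartic algebras over $\Q_p$ have total mass $1+p^{-1}+2p^{-2}+p^{-3}$, and the evenly ramified ones have mass $p^{-2}+p^{-3}$. So $p$ is evenly ramified with probability $\delta_p$, and $\E(2^{\omega(K)})=\kappa$.

Let $E=\Q_p(\sqrt\Delta)$ be ramified, and let $E'$ be its twist by the unramified quadratic character. The quartic algebras over which $\sqrt\Delta$ is unramified are of two kinds. First there are $E^2$, $E'^2$, $E\times E'$, and a biquadratic and a cyclic field with ramification index $2$. Their total mass is $|\Delta|_p^2(\frac18+\frac18+\frac14+\frac14+\frac14)=|\Delta|_p^2$. Second there are the ramified quadratic extensions of $E$ and of $E'$, which have total mass $|\Delta|_p^2/p$ by Serre's mass formula. So the probability is $\delta_p$ for odd $p$. For $p=2$ it is $3/68$ if $4\,\|\,\Delta$ and $3/272$ if $8\mid\Delta$.

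Summing over $1$ and all fundamental discriminants gives
\[
\E(\gen^+(K))=\Big(1+\frac3{68}+\frac6{272}\Big)\prod_{p>2}(1+\delta_p)=\frac{29}{32}\kappa .
\]
The same sum weighted by the sign of $\Delta$ is $\kappa'$. Hence $\E(\gen(K))=\frac{29}{64}\kappa+\frac12\kappa'$ if $r_1>0$, while $\gen=\gen^+$ if $r_1=0$. The tail bound in the previous proof justifies these infinite sums and products. Now apply Theorem~\ref{T:family}.
\end{proof}

\section{Pairs of pencils and ternary quadratic spaces}\label{S:space}

In this section, we parametrize the pairs $P,P'\in\cV$ with $\det P=\det P'$ and a given upper left corner of $P'$. We always write $f$ for the common determinant, and $\alpha,\beta$ for the classes of $P,P'$.

\subsection{The parametrization}
Write
\[
P'=\begin{pmatrix}M&c\\ c^T&c_3\end{pmatrix},\qquad c=(c_1,c_2)^T,\qquad q=\det M,\qquad d=\disc q.
\]
With $c^\sharp=(c_2,-c_1)$, we have
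\begin{equation}\label{E:det}
f=c_3q-M(c^\sharp,c^\sharp).
\end{equation}
If $f$ is separable then $q\ne0$ by (F1). If $f$ is irreducible and $\beta\neq0$ then $d\neq0$, since otherwise $\beta=-q(\vartheta)$ would come from $k^\times$. Let $N\subset\SL_3$ be the group of changes of basis $e_3\mapsto e_3+n_1e_1+n_2e_2$. It fixes $M$ and sends $c$ to $c+Mn$.

Fix $M\in\cW(k)$ with $d\ne0$. Choose the coordinate $t$ so that $\infty$ is not a root of $q$, and let $F=k[\theta]=k[t]/(q)$. A change of coordinate only rescales the $F$-valued forms below. The module $J_F=F^2/\ker M(\theta)$ is free of rank one over $F$, and $M(\theta)$ induces a nondegenerate form $b$ on it. The natural map $k^2\to J_F$ is bijective. If $M=tA+B$, then $\theta$ acts on $k^2$ by
\begin{equation}\label{E:theta}
-\operatorname{adj}(B)A/\det A .
\end{equation}
Let $v\in J_F$ be the image of $c^\sharp(\theta)$. By \eqref{E:det}, to give $(P,P')$ modulo $N$ is to give a pair $(P,v)\in\cV\times J_F$ with
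\begin{equation}\label{E:Pv}
\det P(\theta)=-b(v,v).
\end{equation}

\begin{definition}
An \emph{oriented space} is a free $F$-module $U$ of rank $3$ with a symmetric form $\langle\,,\rangle$ and an isometry $\bigwedge^3U\simeq(J_F,-b)$. Its automorphism group is $H=\operatorname{Res}_{F/k}\SO(U)$. We define a pencil $\bP$ on the six-dimensional $k$-space $U$ by $\bP(\theta)(y,y')=\langle y,y'\rangle$.
\end{definition}

A triple $y\in U^3$ gives a solution of \eqref{E:Pv}, namely $P=(\bP(y_i,y_j))$ and $v=y_1\wedge y_2\wedge y_3$. Conversely, a solution with $f(\theta)\in F^\times$ makes $(F^3,P(\theta))$ an oriented space with a basis. So \emph{the solutions with $f(\theta)\in F^\times$ correspond to the $H(k)$-orbits of bases of $U$, as $U$ runs over the oriented spaces.}

Over $\bar k$, the pencil $\bP$ is the orthogonal sum of two ternary forms, multiplied by the two linear factors of $q$. So $\det\bP$ is a constant times $q^3$, and $\bP^*=q\bP^{-1}$ is a pencil on the $k$-dual of $U$.

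\begin{lemma}\label{L:third}
Let $y$ be a basis of $U$ with $P$ nondegenerate, and let $T$ be its $k$-span. In dual bases of $U$ extending $y$, the restriction $P''$ of $\bP^*$ to the annihilator $T^\perp$ has determinant $(q^3/\det\bP)f$. Its class is $\alpha+\beta$.
\end{lemma}

\begin{proof}
Let $\Delta_i$ be the leading $i\times i$ minor of $\bP$, so $\Delta_3=f$. By Jacobi's identity for the minors of an inverse, $\det P''=q^3\Delta_3/\det\bP$, and the last principal $2\times2$ minor of $P''$ is $q^2\Delta_4/\det\bP$. Since $\Delta_3(\vartheta)=0$, Sylvester's identity shows that $-\Delta_2(\vartheta)\Delta_4(\vartheta)$ is a square. Taking general bases of $T$ and $U/T$, we see from (F1) that the class of $P''$ is $\Delta_2(\vartheta)q(\vartheta)$ up to $k^\times$.
\end{proof}

\subsection{Spin structures}
Next, we describe the lifts of $\beta$ to $H^1(k,W_0)$ in terms of $U$ alone. For a symplectic plane $(E,[\,,])$, give $\Sym^2E$ the form with $\langle s^2,s'^2\rangle=[s,s']^2$, and its natural orientation. A generator of $J_F$ lets us rescale the form on $U$, by an element of $F^\times$ independent of $U$, so that $U$ becomes a twisted form of this oriented space. Another generator gives a canonically isomorphic result. Fix an oriented isometry $U\otimes_k\bar k\simeq\Sym^2E_1\times\Sym^2E_2$.

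Each $\sigma$ in the Galois group of $k$ acts through a semilinear symplectic map of $E_1\oplus E_2$, which may swap the summands and is unique up to a sign on each. So it gives a semilinear isometry $\tilde\sigma$ of $E_1\otimes E_2$, unique up to sign.

\begin{definition}
A \emph{spin structure} $\fs$ on $U$ is a choice of the $\tilde\sigma$ that forms a continuous action.
\end{definition}

A spin structure exists exactly when the Brauer class of the conic of $U$ has trivial corestriction to $k$ (see \cite[\S15.B]{KMRT}). The spin structures then form a torsor under $k^\times/k^{\times2}$. An element $h\in H(k)$ acts on them through $\sn(h)$, the norm from $F$ to $k$ of its spinor norm.

\begin{lemma}\label{L:spin}
Let $y$ be a basis of $U$ with $P$ nondegenerate. There is a natural $k^\times/k^{\times2}$-equivariant surjection $\fs\mapsto\xi(y,\fs)$ from the spin structures on $U$ to the lifts of $\beta$ to $H^1(k,W_0)$.
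\end{lemma}

\begin{proof}
Write $P=tA+B$, where we may assume $\det A\neq0$. Choose vectors $p_i\in\bar k^3$ representing $\cB$, compatibly with the Galois action. The image of $p_i$ in $U\otimes\bar k$ is isotropic, so it equals $(s_i^2,s_i'^2)$ for some $s_i\in E_1$ and $s_i'\in E_2$. Then $z_i=s_i\otimes s_i'$ is defined up to sign. Put $r_{ij}=[s_i,s_j][s_i',s_j']/A(p_i,p_j)$. Since $P(t)(p_i,p_j)=(t-\vartheta_{ij})A(p_i,p_j)$, we have
\[
r_{ij}^2=a\,q(\vartheta_{ij})\quad\text{for some }a\in k^\times .
\]

We claim that the three signs $r_{12}/r_{34}$, $r_{13}/r_{24}$, $r_{14}/r_{23}$ are equal. The quotient of the first two is $r_{12}r_{34}q(\vartheta_{13})/(r_{13}r_{24}q(\vartheta_{12}))$. It involves the $s_i,s_i'$ only through the cross-ratios of $\cB$ on the conics at the two roots $\theta_1,\theta_2$ of $q$. So it is a regular function of $(\theta_1,\theta_2)$, ranging over all pairs of non-roots of $f$, with values $\pm1$. It is therefore constant. When $\theta_1=\theta_2$ we may take $s_i'=s_i$. Then $r_{ij}$ is proportional to $\theta_1-\vartheta_{ij}$, and the quotient is $1$. This proves the claim.

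After changing the sign of $z_1$ if necessary, $r_{ij}$ depends only on $\vartheta_{ij}$. This fixes the $z_i$ up to an even number of sign changes. Write $\tilde\sigma z_i=(-1)^{\epsilon_{\sigma i}}z_{\sigma i}$. Then
\[
\sigma(r_{ij})=(-1)^{\epsilon_{\sigma i}+\epsilon_{\sigma j}}r_{\sigma i,\sigma j}.
\]
So $\epsilon\in W_0$, and its image in $V$ is a Kummer cocycle of $aq(\vartheta)$, whose class is $\beta$ by (F1). Changing the sign of $\tilde\sigma$ adds $(1,1,1,1)$ to $\epsilon$. Hence the spin structures are exactly the lifts of this cocycle to a cocycle in $W_0$.
\end{proof}

\subsection{Local models}
We measure elements of $F$ in the basis $1,\theta$, and elements of $J_F$ in the standard basis of $k^2$. Note that the bounds in the next lemma are uniform as $d\to0$.

\begin{lemma}\label{L:local}
Let $(P,P')$ range over a compact set of pairs of nondegenerate pencils over $\Q_w$ with equal determinants. Whenever $d\neq0$ and $f(\theta)\in F^\times$, there is, after a bounded change of the coordinate $t$ depending only on $M$, an oriented isometry
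\[
U\simeq\langle u_1\rangle\perp\langle u_2\rangle\perp\big(J_F,-b/(u_1u_2)\big)
\]
for which $\theta$, its action on $J_F$, the $u_i^{\pm1}$, and the $y_i$ are bounded. For each $M$, the $u_i$ can be taken from a set of bounded size.

If $p$ is odd, $P,P'\in\cV(\Z_p)$, and $f$ is maximal, then we can arrange, by a change of $t$ in $\GL_2(\Z_p)$, that $\cO=\Z_p[\theta]$ is an order, that $u_i\in\cO^\times$, and that the $y_i$ lie in $\cO\oplus\cO\oplus J$, where $J$ is the image of $\cO^2$ in $J_F$.
\end{lemma}

\begin{proof}
The form $q$ is bounded away from $0$, so we can make its leading coefficient comparable to its size. Over $\Z_p$ we can make the leading coefficient divide $q$, because $\PP^1(\F_p)$ has at least three points. This bounds $\theta$ and \eqref{E:theta}.

At every point of the compact set, including those with $d=0$, the pencil $P$ has rank at least $2$ at each root of $q$. So $P(\theta)$ has an orthogonal basis $y_1',y_2',y_3'$ of determinant $1$ over $\Q_w[t]/(q)$, with $u_i=\langle y_i',y_i'\rangle$ invertible for $i=1,2$. The same Gram-Schmidt steps work in a neighborhood, so by compactness this basis and the $u_i^{\pm1}$ can be taken bounded. Sending $y_3'$ to $v$ gives the isometry, by \eqref{E:Pv}. We may multiply the $u_i$ by squares of bounded units, which leaves boundedly many possibilities. In the last case the same argument works over $\cO$, since $P$ has rank at least $2$ everywhere modulo $p$.
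\end{proof}

\section{Upper bounds}\label{S:upper}

In this section, we prove \eqref{E:second}, and show that few pairs of Selmer classes have very skew lattices.

Fix compact sets of nondegenerate pencils $\Omega_\infty\subset\cV(\R)$ and $\Omega_p\subset\cV(\Z_p)$ for $p\in\Sigma$, with $\Omega_p$ stable under $\GL_2(\Z_p)\times\SL_3(\Z_p)$. Implied constants, and constants called $C$, may depend on these sets. We call $P\in\cV(\Z)$ \emph{admissible} if $P\in\Omega_p$ for $p\in\Sigma$, and $\det P$ is irreducible and maximal outside $\Sigma$. Take the sets large enough. Then, by (F2) and strong approximation, every $\alpha\in\Sel_\Sigma(L)$ is the class of an admissible pencil whose determinant is a fixed multiple of the maximal form of $L$.

Write an admissible pencil as $P=R\,(g_2,g_3)P_0$, with $R\asymp|D_L|^{1/12}$, $g_i\in\SL_i(\R)$, and $P_0\in\Omega_\infty$. Then $g_2$ and $g_3$ make $\Z^2$ and $\Z^3$ into Euclidean lattices of covolume $1$. Up to bounded factors, we write their successive minima as $e^{-r}\le e^{r}$ and $\mu_1(\alpha)\le\mu_2(\alpha)\le\mu_3(\alpha)$, with $\mu_1\mu_2\mu_3=1$. By (F2) and properness they depend, up to bounded factors, only on $L$ and on $(L,\alpha)$. Put $\sigma(\alpha)=\log(\mu_3(\alpha)/\mu_1(\alpha))$. The \emph{skewness} of $(L,\alpha,\beta)$ is the maximum of $r$, $\sigma(\alpha)$, $\sigma(\beta)$, and $\sigma(\alpha+\beta)$.

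\begin{proposition}\label{P:skew}
For $\tau\geq0$, the number of triples $(L,\alpha,\beta)$ of skewness at least $\tau$, with $L$ a cubic field, $|D_L|\leq X$, and $\alpha,\beta\in\Sel_\Sigma(L)$ linearly independent, is $O(Xe^{-\tau/7})$.
\end{proposition}

There are $O(X)$ cubic fields with $|D_L|\leq X$ \cite{DH71}, so the case $\tau=0$ gives \eqref{E:second}. We need two lemmas.

\begin{lemma}\label{L:sublattices}
In a Euclidean lattice $\Lambda$ of rank $6$, the number of primitive sublattices $T$ of rank $3$ such that $T$ has successive minima $\asymp t_i$ and $\Lambda/T$ has successive minima $\asymp t_j'$ is $O\big(\prod_{i,j}\max(1,t_i/t'_j)\big)$.
\end{lemma}

\begin{proof}
If one such $T$ exists, then $\Lambda$ has $\ll\prod_l\max(1,t_i/t_l)\prod_j\max(1,t_i/t_j')$ vectors of length $O(t_i)$. Each $T$ contains $\gg\prod_{i,l}\max(1,t_i/t_l)$ independent triples whose $i$th vector has length $O(t_i)$, and each of these triples determines $T$.
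\end{proof}

For $M=tA+B\in\cW(\Z)$ with $d\neq0$, let $m^*(M)$ be the product of the primes modulo which $A$ and $B$ are linearly dependent.

\begin{lemma}\label{L:fixedM}
Fix $M\in\cW(\Z)$ with $d\neq0$, an element $g_2\in\SL_2(\R)$, and positive numbers $R,\nu_1,\nu_2,\mu_i,\mu_j'$. Put $\lambda=\nu_1\nu_2$. Consider the pairs $(P,P')$ of admissible pencils with equal determinants such that $P'$ has corner $M$,
\begin{equation}\label{E:box}
R^{-1}\big(g_2,\operatorname{diag}(\nu_1^{-1},\nu_2^{-1},\lambda)\big)P'\in N(\R)\Omega_\infty ,
\end{equation}
and $\mu_i(\alpha)\asymp\mu_i$ and $\mu_j(\alpha+\beta)\asymp\mu_j'$. Their number modulo $\SL_3(\Z)\times N(\Z)$ is
\[
\ll C^{\omega(m^*(M))}(R\lambda)^6\prod_{i,j}\max(1,\mu_i\mu_j'/\lambda).
\]
\end{lemma}

\begin{proof}
By (F2) and properness, boundedly many $N(\Z)$-orbits give the same $(P,v)$. So we count oriented spaces $U$ with a lattice $T=\sum\Z y_i$. For each of these we construct a Euclidean lattice in $U$ whose quotient by $T$ has a known shape.

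\emph{Step 1: finite primes.} Let $\Lambda_p=\cO\oplus\cO\oplus J$, in the model of Lemma~\ref{L:local}. For $p\notin\Sigma$ it contains $T$, and does so primitively because $f$ is primitive. If also $p\nmid q$, then $J=\Z_p^2$ by \eqref{E:theta}. So $\det\bP$ is a unit times $q^3$ on $\Lambda_p$, and $\bP^*$ is integral on the dual lattice. By Lemma~\ref{L:third}, the pencil $P''$ on $T^\perp=(\Lambda_p/T)^\vee$ is integral, with determinant a unit times $f$. For $p\in\Sigma$, all of this holds up to bounded factors. In these cases put $\Lambda_p'=\Lambda_p$.

Now suppose that $p\notin\Sigma$ divides $q$. We have $M\not\equiv0\pmod p$ by \eqref{E:det}. A pencil of singular binary forms has a common kernel, so in a suitable basis
\[
M=\begin{pmatrix}\ell&p\ell_1\\p\ell_1&p\ell_2\end{pmatrix},\qquad f=c_3q-\ell c_2^2+2p\ell_1c_1c_2-p\ell_2c_1^2,
\]
with $\ell\not\equiv0$. If $\ell_2\equiv0$, then $f$ is divisible by $p^2$ at the root of $c_2$, contrary to maximality. So $q'=q/p\equiv\ell\ell_2$ is primitive, and $f\equiv-\ell c_2^2$. Again $J=\Z_p^2$ by \eqref{E:theta}, and now $\det\bP$ is a unit times $q^3/p^2$.

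The ideal generated by $\ell(\theta)$ in $\cO/p$ has order $p$, so the restriction of $\bP$ to $J$ is congruent to a unit multiple of $M$. It follows that $\bP^*$ is integral, and is congruent to a unit times $\ell z^2$ for a linear form $z$ on $\Lambda_p^\vee$. Since $\det P''$ is a unit times $p^2f$, the form $z$ is non-zero modulo $p$ on $T^\perp$. So in a suitable basis, and up to units,
\[
P''=\begin{pmatrix}\ell'&p\tilde c^T\\ p\tilde c&pM_2\end{pmatrix},\qquad \ell'\equiv\ell,\qquad f=\ell'\det M_2-pM_2(\tilde c^\sharp,\tilde c^\sharp).
\]
Thus $\det M_2$ has a double root modulo $p$. The matrix $M_2$ does not vanish modulo $p$ at this root, since $f$ is maximal. So the two binary forms in $M_2$ are independent modulo $p$ and have resultant zero, and they have a common zero over $\F_p$. This gives a primitive $\phi\in T^\perp$ with
\begin{equation}\label{E:phi}
z(\phi)\equiv0\pmod p,\qquad \bP^*(\phi,\phi)\equiv0\pmod{p^2}.
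\end{equation}
Let $\Lambda_p'\subset\Lambda_p$ be the kernel of $\phi$ modulo $p$. On $(\Lambda_p'/T)^\vee=T^\perp+\Z_p\phi/p$, the pencil $P''$ is integral with determinant a unit times $f$.

There are $O(p^2)$ possibilities for $\Lambda_p'$ inside $\Lambda_p$. Indeed, on the five-dimensional space $z=0$ over $\F_p$, the pencil $\bP^*/p$ has non-zero determinant. Its two forms are not proportional, because $\theta$ is not a scalar on $\cO/p$. So \eqref{E:phi} defines an intersection of two quadrics in $\PP^4$ of dimension $2$.

\emph{Step 2: the real place.} Apply Lemma~\ref{L:local} to the rescaled pencil in \eqref{E:box} and the corresponding rescaling of $P$. The rescaled $q$ has discriminant $d_0=d/(R\lambda)^4$. We obtain a Euclidean structure on $U\otimes\R$ in which, after applying $g_2$, the pencils $\bP/R$ and $\bP^*/(R\lambda^2)$ are bounded. The lattice $T$ has successive minima $\asymp\mu_i$.

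Let $\Lambda'\subset U$ have completions $\Lambda_p'$, and let $T'=\Lambda'\cap\Q T$, which is commensurable with $T$ with bounded index. By Lemma~\ref{L:third}, $P''/(R\lambda^2)$ lies in a compact set of nondegenerate pencils when written in an orthonormal basis. By Step 1, in a basis of $(\Lambda'/T')^\vee$ the pencil $P''$ is admissible of class $\alpha+\beta$, up to a bounded change at $\Sigma$. Comparing determinants, $(\Lambda'/T')^\vee$ has covolume $\asymp\lambda^{-3}$, and hence successive minima $\asymp\mu_j'/\lambda$. So those of $\Lambda'/T'$ are $\asymp\lambda/\mu'_j$.

\emph{Step 3: volumes.} On $\operatorname{Lie}H$ take the form $\operatorname{Tr}_{F/\Q}\operatorname{tr}(X_1X_2)$, and at each place give a lattice the volume $|\disc|_w^{1/2}$. The product of the resulting Haar measures is the Tamagawa measure, so $\vol(H(\A)/H(\Q))\leq4$ \cite{We82}.

Let $m$ be the product of the primes outside $\Sigma$ that divide $q$. Consider the lattice in $\operatorname{Lie}H$ spanned by the maps $\langle y',\cdot\rangle y-\langle y,\cdot\rangle y'$, with $y,y'$ in different summands of $\Lambda_p$. It is an orthogonal sum of a copy of $\cO$, of discriminant $d/m^2$, and two copies of $J$, of discriminant $d/m$. These values hold up to units, or up to bounded factors if $p\in\Sigma$. By the Cayley transform, the stabilizer of $\Lambda_p$ in $H(\Q_p)$ has volume $\gg|d^3/m^4|_p^{1/2}$. In the same way, the elements of $H(\R)$ that distort the Euclidean structure by a bounded amount have volume $\gg|d_0|^{3/2}$.

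If $p\notin\Sigma$ and $p\nmid m^*(M)$, then $\Lambda_p$ is a free unimodular $\cO$-lattice. Its oriented isometry class does not depend on $u_1,u_2$, and its stabilizer has volume $|d|_p^{3/2}|\SO_3(\cO/p)|p^{-6}=|d|_p^{3/2}(1+O(p^{-2}))$. So the product $\mathcal U\subset H(\A)$ of all these sets satisfies
\[
\vol(\mathcal U)^{-1}\ll C^{\omega(m^*(M))}(R\lambda)^6m^{-2}.
\]

\emph{Step 4: counting.} There are $O(C^{\omega(m^*(M))})$ choices for the collection of local models, and each determines at most one $U$ by the Hasse-Minkowski theorem. Fix one. Each $h\in H(\A)$ pulls the local models back to a Euclidean lattice $\Lambda\subset U$. Count the pairs $(\Lambda',T')$ in $\Lambda$, where $\Lambda'$ is given by solutions of \eqref{E:phi}, and $T'$ and $\Lambda'/T'$ have the successive minima found in Step 2. By Lemma~\ref{L:sublattices} there are
\[
\ll C^{\omega(m)}m^2\prod_{i,j}\max(1,\mu_i\mu_j'/\lambda)
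\]
of them. Integrate this count over $H(\A)/H(\Q)$ and unfold. Each orbit that we want to count contributes $\gg\vol(\mathcal U)$. As $m\mid m^*(M)$, the lemma follows.
\end{proof}

Over a box centered at $0$ whose sides are between $R^{1/2}$ and $R^{O(1)}$, we have
\begin{equation}\label{E:mstar}
\sum_{M:\ d\neq0}C^{\omega(m^*(M))}\ll\text{(the volume of the box)}.
\end{equation}
Indeed, $m^*\leq R^{O(1)}$ has a divisor $n\leq R^{1/2}$ with $\omega(m^*)\ll\omega(n)+1$, and the condition $p\mid m^*$ has density $O(p^{-2})$.

\begin{proof}[Proof of Proposition~\ref{P:skew}]
We may assume $|D_L|\asymp X=R^{12}$. The problem is symmetric in $\alpha,\beta,\alpha+\beta$, so we may assume that $\sigma=\sigma(\beta)$ is the largest of their three values. Fix $r$ and all the successive minima up to bounded factors. Write $\mu_i,\nu_i,\mu_i'$ for the minima of $\alpha,\beta,\alpha+\beta$, and $\lambda=\nu_1\nu_2=1/\nu_3$.

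Take $P'$ in reduced bases of $\Z^2$ and $\Z^3$. Then \eqref{E:box} holds with $g_2=\operatorname{diag}(e^r,e^{-r})$, after enlarging $\Omega_\infty$. It still holds if we add to the second basis vector at most $e^{2r}$, respectively $\nu_2/\nu_1$, times the first. So each triple gives $\gg e^{2r}\nu_2/\nu_1$ of the pairs in Lemma~\ref{L:fixedM}.

The entries of the two matrices in $P'$ are $O(A_{ij})$ and $O(B_{ij})$, where $A_{ij}=Re^{-r}\nu_i\nu_j$ and $B_{ij}=Re^r\nu_i\nu_j$. Since $\beta\ne0$, the first basis vector is not a common zero, so $B_{11}\gg1$. Since $f$ is irreducible, the first matrix is invertible, so $A_{22}\gg1$ and $Re^{-r}\gg1$. Hence the number of $M$ is
\[
\ll(R\lambda)^6\max(1,A_{11}^{-1})\max(1,A_{12}^{-1}).
\]
The weight $C^{\omega(m^*)}$ multiplies this by $O_\varepsilon(e^{\varepsilon(r+\sigma)})$. This follows from \eqref{E:mstar} if $A_{11}\geq R^{1/2}$. Otherwise $r+\sigma\gg\log R$, and it follows from the divisor bound.

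Put $a=\log\nu_3$ and $a'=-\log\nu_1$, so that $a+a'=\sigma$ and both lie in $[\sigma/3,2\sigma/3]$. Put $x_i=-\log\mu_i$ and $x_j'=-\log\mu_j'$. Then
\[
\prod_{i,j}\max(1,\mu_i\mu_j'/\lambda)=\lambda^{-9}e^{G},\qquad G=\sum_{i,j}\max(0,x_i+x_j'-a).
\]
The vectors $x$ and $x'$ lie in the triangle with vertices $0$, $\frac\sigma3(2,-1,-1)$, and $\frac\sigma3(1,1,-2)$. The function $G$ is convex. Its values at pairs of vertices are $0$, $2\sigma-3a$, $\frac43\sigma-a$, $2\sigma-2a$, and $\frac83\sigma-4a$. Hence $G\leq2\sigma-2a=2a'$.

Since $\lambda^3\nu_1/\nu_2=e^{-2\sigma}$ and $A_{12}\gg e^{-a}$, Lemma~\ref{L:fixedM} bounds the number of triples by
\[
\ll Xe^{\varepsilon(r+\sigma)}\,e^{-2\sigma+2a'+a}\,\max(e^{-2r},B_{11}^{-1}).
\]
We have $-2\sigma+2a'+a=-a\leq-\sigma/3$. Also $B_{11}\gg e^{2r-4\sigma/3}$, so the last factor is $\ll\min(1,e^{-2r+4\sigma/3})\leq e^{-r/4+\sigma/6}$. The bound is therefore $O(Xe^{\varepsilon(r+\sigma)-r/4-\sigma/6})$. For given $r$ and $\sigma$ there are $(1+\sigma)^{O(1)}$ choices of the minima, and summing proves the proposition.
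\end{proof}

\section{Equidistribution of periodic orbits}\label{S:equi}

In this section, we prove the equidistribution statement that replaces lattice point counting. Let $H_0\subset\SL_6(\R)$ be the identity component of the special orthogonal group of a ternary space over $\C$, or of two indefinite ternary spaces over $\R$. Let $\Gamma$ be a congruence subgroup of $\SL_6(\Z)$. A point of $\SL_6(\R)/\Gamma$ gives a lattice in $\R^6$.

\begin{proposition}\label{P:equi}
Let $H_0x_n\subset\SL_6(\R)/\Gamma$ be closed orbits of finite volume. Suppose that
\begin{itemize}
\item[(a)] no proper non-zero $H_0$-invariant subspace of $\R^6$ is rational for $x_n$, and
\item[(b)] the least norm of a non-zero $H_0$-invariant symmetric form, or of a non-scalar endomorphism commuting with $H_0$, that is integral on $x_n$ tends to infinity.
\end{itemize}
Then the invariant probability measures on $H_0x_n$ converge weakly to the Haar probability measure.
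\end{proposition}

\begin{proof}
Choose a one-parameter unipotent subgroup of $H_0$ that is non-trivial in each simple factor. It acts ergodically on each orbit, and its conjugates generate $H_0$. So by (a), it preserves no proper rational subspace of almost every lattice in the orbit. The quantitative non-divergence theorem \cite{KM98} then shows that the measures are tight.

Consider a limit along a subsequence. By the theorems of Ratner \cite{Ra91} and of Mozes and Shah \cite[Theorem 1.1]{MS95}, it is the invariant measure on a closed orbit $Gx$ of a connected group $G$, and there are $g_n\to1$ with $g_nH_0x_n\subset Gx$ for large $n$. Moreover $G$ is the identity component of the real points of a group defined over $\Q$ with respect to the lattice $x$ \cite{Sh91}. By (a), this group acts irreducibly over $\Q$, so it is reductive.

The complexified Lie algebra $\mathfrak g$ of $G$ contains a conjugate of $\mathfrak{so}_3\oplus\mathfrak{so}_3$. Under this subalgebra, the two off-diagonal blocks of $\mathfrak{sl}_6$ are two copies of one irreducible representation, which does not occur in the diagonal blocks. If $\mathfrak g$ contains no copy of it, then $G$ commutes with a non-scalar endomorphism. If $\mathfrak g$ contains both, then $\mathfrak g=\mathfrak{sl}_6$. If it contains exactly one, this copy is not a single block, because $\mathfrak g$ is reductive. Then $\mathfrak g$ contains a conjugate of $\mathfrak{so}_6$, and equals it since $\mathfrak{so}_6$ is maximal.

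So if $G\ne\SL_6(\R)$, it fixes a non-zero symmetric form or a non-scalar endomorphism. We can take this tensor to be integral on $x$, and hence on every lattice in $Gx$. Its translate by $g_n^{-1}$ is bounded, $H_0$-invariant, and integral on $x_n$. This contradicts (b).
\end{proof}

\section{Counting Selmer elements}\label{S:count}

In this section, we prove Theorem~\ref{T:count}. Put $R=X^{1/12}$.

\subsection{A weighted count}
By (F3), the fields in $\cK(X)$ correspond to orbits, with trivial stabilizers, of pencils $P$ lying in certain compact open sets $\cV_p\subset\cV(\Q_p)$. For $p\notin\Sigma$, the set $\cV_p$ consists of the integral pencils with maximal determinant. Let $\varphi_p$ be the characteristic function of $\cV_p$. Let $\varphi\geq0$ be a continuous function with compact support in the nondegenerate real pencils of the given signature, and put $\varphi_\infty(P)=\varphi(P/R)$. We will show that
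\begin{equation}\label{E:goal}
\sum_{(P,\xi)}\prod_w\varphi_w(P)\sim2\rho\,c_\varphi X,\qquad c_\varphi=\int\varphi\cdot\prod_p\vol(\cV_p).
\end{equation}
Here $P\in\cV(\Q)$ gives an $S_4$-quartic field $K$, and $\xi\in\Sel(K)$ is generic.

This implies the theorem. Indeed, each triple $(L,\alpha,\beta)$ comes from boundedly many $(K,\xi)$. By Proposition~\ref{P:skew}, we may discard those of large skewness or with $|D_K|\leq\varepsilon X$. The other $P/R$ lie in a compact part of a fundamental domain, whose characteristic function we approximate from above and below by functions $\varphi$. We then compare with (F4).

We now put weights on $P'$. For $p\notin\Sigma$, let $\varphi_p'$ be the characteristic function of $\cV(\Z_p)$. For $p\in\Sigma$, choose a locally constant, $\SL_3(\Z_p)$-invariant function $\varphi_p'\geq0$ of compact support such that
\begin{equation}\label{E:orb}
\int_{\SL_3(\Q_p)}\varphi_p'(gP')\,dg=\vol\SL_3(\Z_p)\quad\text{whenever }\det P'\in\det\cV_p .
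\end{equation}
For $p\notin\Sigma$, (F2) shows that \eqref{E:orb} holds if $\beta$ is unramified, and that the integral is $0$ otherwise. After multiplying all pencils by a fixed integer supported on $\Sigma$, we may assume that $\varphi_p$ and $\varphi_p'$ are supported in sets $\Omega_p$ as in Section~\ref{S:upper}.

Choose a continuous $N(\R)$-invariant function $\varphi'\geq0$ on the nondegenerate real pencils with $d\neq0$, compactly supported modulo $N(\R)$, such that
\[
\int_{N(\R)\backslash\SL_3(\R)}\varphi'(gP')\,dg=1\quad\text{whenever }\det P'\in\det(\operatorname{supp}\varphi).
\]
By (F1), we may also require that $q$ is definite on the support whenever $f$ has three real roots and $\beta=0$. For a large parameter $Z$, put $\Phi'_\infty(P')=\varphi'(R^{-1}\operatorname{diag}(Z^{-1},Z^{-1},Z^2)P')$. Put $\Phi'_p(P')=\int_{N(\Q_p)}\varphi'_p(nP')\,dn$.

Our last requirement ensures that $H(\R)$ has no compact factor whenever the weight is non-zero and $U\otimes\R$ has a spin structure. This is clear if $F\otimes\R=\C$ or if $P$ has a real common zero. In the remaining case $f$ has three real roots and $\beta\neq0$, so the roots of $q$ lie in different arcs between the roots of $f$. The form $P(t)$ is definite on at most one arc. The existence of a spin structure then forces both factors of $U\otimes\R$ to be indefinite.

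For a local spin structure $\fs$, let
\[
\Phi_w(P,P',\fs)=\varphi_w(P)\,\Phi_w'(P')\,\mathbf 1\big[\xi(y,\fs)\in\cL_w\big].
\]
Let $\cN$ be the sum of $\prod_w\Phi_w$ over the rational $(P,P',\fs)$ modulo $N(\Q)$ such that $K$ is $S_4$-quartic and $\beta\neq0,\alpha$. We call such terms \emph{generic}.

\begin{proposition}\label{P:N}
For fixed $Z$, we have $\cN\sim2\rho\,c_\varphi XZ^6/(\zeta(2)\zeta(3))$.
\end{proposition}

\begin{proof}[Proof that Proposition~\ref{P:N} implies \eqref{E:goal}]
Since $H^0(\Q,V)=0$, the map in Lemma~\ref{L:spin} is bijective for generic terms. So $\cN$ is the sum in \eqref{E:goal} with the extra weight $\sum_{g\in N(\Q)\backslash\SL_3(\Q)}\prod_w\Phi_w'(gP')$. By \eqref{E:orb}, this weight is an average, over the admissible lattices of class $\beta$, of the sum of $\Phi'_\infty$ over the pairs $(e_1,e_2)$ that extend to a basis.

The pairs that contribute have lengths $\asymp Z$ and span an area $\asymp Z^2$. If there is one, then the lattice has a basis of length $O(Z)$, and so it has $O(Z^3)$ vectors of length $O(Z)$. Hence the weight is always $O(Z^6)$. For bounded skewness, counting lattice points with M\"obius inversion shows that it is $(1+o(1))Z^6/(\zeta(2)\zeta(3))$ as $Z\to\infty$, uniformly. We conclude by Proposition~\ref{P:skew}.
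\end{proof}

\subsection{Local integrals}
On pairs $(P,P')$ with equal determinants, modulo $N$, we use the measure $dP\,dP'/(df\,dn)$. We give each local spin structure the mass $\frac12$. Let $I_w$ be the integral of $\Phi_w$.

\begin{lemma}\label{L:integral}
We have $\prod_wI_w=\rho\,c_\varphi XZ^6/(\zeta(2)\zeta(3))$.
\end{lemma}

\begin{proof}
The pullback of $dP'/df$ under $g\mapsto gP'$ is $j(f)\,dg$. The function $j$ is regular and nowhere zero on the separable forms, and is homogeneous of degree $0$. So it is a rational constant, which disappears by the product formula.

Fix $P$. By (F1) and \eqref{E:orb}, each class $\beta$ in the image of $\cL_w$ has weight $|H^0(V)|^{-1}$ times $\vol\SL_3(\Z_p)$, or times $Z^6$ if $w=\infty$. By Lemma~\ref{L:spin}, each lift of $\beta$ comes from
\[
|\ker(H^1(\F_2)\to H^1(W_0))|=2|H^0(V)|/|H^0(W_0)|
\]
spin structures. Hence each element of $\cL_w$ contributes $|H^0(W_0)|^{-1}$, and these add up to $\rho_w$. Finally, $\prod_p\vol\SL_3(\Z_p)=1/(\zeta(2)\zeta(3))$.
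\end{proof}

\subsection{The count for a fixed corner}
Fix $Y>\max\Sigma$ and an integer $l$, and let $S$ consist of $\infty$ and the primes $p\leq Y$. We only need to consider $M\in\cW(\Z)$ with $M/R$ in a fixed compact set on which $d\neq0$. Call such an $M$ \emph{good} if $p^l\nmid d$ for $p\leq Y$ and $p^2\nmid d$ for $p>Y$. For good $M$ and large $R$, the algebra $F$ is a field, $|D_F|\gg R^4$, and $F$ is ramified at a prime greater than $Y$.

Let $M$ be good and $p>Y$. Then $\cO$ is the maximal order of $F\otimes\Q_p$, and $J$ is unimodular. Exactly one oriented space over $F\otimes\Q_p$ contains unimodular $\cO$-lattices, and $H(\Q_p)$ permutes them transitively. Up to a unit scaling of the form, such a lattice is $\Sym^2\cO^2$. This gives a spin structure, well defined up to $\Z_p^\times$. We call the two resulting spin structures \emph{adapted} to the lattice. Let $e_p(P,v,\fs)$ be the number of unimodular lattices that contain $y_1,y_2,y_3$ and to which $\fs$ is adapted. If $e_p\neq0$, then $P$ is integral and $v\in J$, so $P'$ can be taken integral, uniquely modulo $N(\Z_p)$.

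\begin{lemma}\label{L:ep}
If $f$ is maximal at $p$, then $e_p=\Phi_p$. In general, if $p^s\,\|\,\disc f$, the number of unimodular lattices containing the $y_i$ is $O((1+s)^2p^{\lfloor s/12\rfloor})$.
\end{lemma}

\begin{proof}
Suppose $f$ is maximal, $P$ is integral, and $v\in J$. Lemma~\ref{L:local} gives a lattice. It is unique, because the unimodular binary part splits off from any such lattice. The quartic ring of $P$ is maximal, and has a prime $\mathfrak P$ that is unramified over $p$. By (F3), the conics meet transversally at the reduction of the corresponding point of $\cB$, so this point is not in the kernel of $P(\theta)$ modulo any prime. Its image in $\Sym^2\cO^2\otimes\cO_{\mathfrak P}$ is therefore primitive and isotropic, of the form $u\,a^2$ with $u$ a unit.

For the standard spin structure, the image of $\xi$ in $K_{\mathfrak P}^\times/K_{\mathfrak P}^{\times2}$ is then the norm of $u$, which is a unit. By Lemma~\ref{L:sel}(iii), $\xi$ is an unramified class times an element of $\Q_p^\times$. It follows that $\xi\in\cL_p$ exactly when $\fs$ is adapted.

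For the general bound, work at a prime $\fp$ of $\cO$. Take an orthogonal basis $y_1',y_2',y_3'$ of $\sum\cO_\fp y_i$ whose norms have valuations $a_1\leq a_2\leq a_3$. The unimodular lattices are the vertices of the tree of $\operatorname{PGL}_2(F_\fp)$. Those containing $y_i'$ are the vertices within distance $a_i/2$ of a set $C_i$, which is a vertex, the midpoint of an edge, or an apartment. As $y_1'\perp y_2'$ and $p$ is odd, $C_1$ and $C_2$ share no edge. So there are $O((1+a_2)(\Nm\fp)^{\lfloor a_1/2\rfloor})$ lattices.

Both $f(\theta)$ and $f'(\theta)$ are divisible by $\fp^{a_2}$, so $a_2\leq2s$. The discriminant of $f$ has degree $6$ in each matrix of $P$. If $p$ splits, this gives $6\sum_\fp a_1\leq s$. If $p$ is inert or ramified, then $P$ is divisible by $p^{a_1}$ or $p^{\lfloor a_1/2\rfloor}$, respectively. In each case $\prod_\fp(\Nm\fp)^{\lfloor a_1/2\rfloor}\leq p^{s/12}$.
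\end{proof}

Put $\Phi_S=\prod_{w\in S}\Phi_w$, and let $I(M)$ be its integral over the fiber above $M$. Let $\cN^+(M)$ be the sum of $\Phi_S\prod_{p>Y}e_p$ over all rational $(P,v,\fs)$ with $f(\theta)\neq0$. Let $\cN_\tau(M)$ be the part of $\cN$ with corner $M$ and skewness at most $\tau$. By Lemma~\ref{L:ep}, it is part of the sum $\cN^+(M)$.

\begin{proposition}\label{P:corner}
Fix $Z,Y,l,\tau$. As $R\to\infty$, uniformly for good $M$,
\[
\cN_\tau(M)-o(R^6)\leq2\eta(M)I(M)\leq\cN^+(M)+o(R^6),
\]
where $\eta(M)=\prod_{p>Y}p^6/|\SO_3(\cO/p)|=1+O(1/Y)$. The same holds if we impose locally constant conditions at the primes in $S$ on both the sums and the integral.
\end{proposition}

\begin{proof}
It is enough to treat a sequence along which $M/R$ converges over $\R$, and $M$ converges over $\Z_p$ for $p\leq Y$. The limits have $d\neq0$. So for $w\in S$, we can identify $F\otimes\Q_w$, the local oriented spaces, and their spin structures with those of the limit, continuously in $M$. At $\infty$ we first divide the pencils by $R$.

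\emph{Step 1: unfolding.} The spaces $U$ that contribute have a spin structure and are split outside $S$. Any collection of local spaces with spin structures, at the places of $S$, comes from exactly one such $U$. Indeed, the invariants of the conic at the places over $w$ add up to the invariant of the corestriction, which is zero, so the product formula holds.

Fix $U$, and let $w\in S$. By Lemma~\ref{L:local}, a fixed compact subset of $U_w^3$ meets the orbit of every basis in the support of $\Phi_w$. Choose a continuous function $\chi\geq0$ of compact support that is $1$ near this set, and put
\[
\Psi_w(y,\fs)=\Phi_w(P,P',\fs)\,\chi(y)\Big/\int_{H(\Q_w)}\chi(hy)\,dh
\]
for bases $y$, and $\Psi_w=0$ for other triples. This function is bounded and compactly supported. It is jointly continuous in $M$ and $y$ away from the closed null set of non-bases. So along our sequence it lies between fixed continuous functions of compact support, locally constant if $w$ is finite, whose integrals are arbitrarily close. For $p>Y$, fix a unimodular lattice $\Lambda_p$, coming from one global lattice for almost all $p$. Let $\Psi_p$ be the characteristic function of the set where $y\in\Lambda_p^3$ and $\fs$ is adapted, divided by the volume of $\SO(\Lambda_p)$. With $\Psi=\prod_w\Psi_w$, the contribution of $U$ to $\cN^+(M)$ is
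\begin{equation}\label{E:unfold}
\int_{H(\A)/H(\Q)}\sum_{\fs}\sum_{y\in U^3}\Psi(hy,h\fs)\,dh .
\end{equation}
We use the Tamagawa measure, of total mass $2$ \cite{We82}. For each $h$, at most $2^{|S|}$ spin structures contribute.

\emph{Step 2: equidistribution.} Let $\tilde H$ be the simply connected cover of $H$. Decompose $H(\A)/H(\Q)$ into $\tilde H(\A)$-orbits. The group $\tilde H(\A)$ acts trivially on spin structures. Use our identifications at $S$, and bases of the $\Lambda_p$, to view $hU$ as a rational structure on $\A^6$. The associated lattice in $\R^6$ has covolume $\asymp1$. This is because $\det\bP/q^3$ is bounded above and below, both in a basis of the lattice and in the standard basis of $\R^6$. Passing to a subsequence, we may assume that the covolume converges, and rescale it to $1$.

By strong approximation, each $\tilde H(\A)$-orbit gives one closed orbit of finite volume of a fixed group $H_0$ in $\SL_6(\R)/\Gamma$. Here $\Gamma$ depends only on the fixed test functions. We check that Proposition~\ref{P:equi} applies to any sequence of these orbits. Condition (a) holds because $F$ is a field. An integral endomorphism commuting with $H_0$ is an algebraic integer of $F$, so if it is not scalar, its norm is $\gg|D_F|^{1/2}$. An integral invariant form is a combination of the two forms in $\bP$, with rational coefficients of bounded denominator, so if it is not zero, its norm is $\gg R$. This gives (b).

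The triples $y$ that contribute are linearly independent over $\Q$. By Siegel's mean value theorem \cite{We82}, the Haar mean over $\SL_6$ of a sum over independent triples is the integral over $U(\A)^3$. Since the sum is non-negative, the lower limit of its means over our orbits is at least this integral.

For the upper bound, consider a term of $\cN_\tau(M)$. The vectors $hy_i$ are bounded. The quotient of the lattice by their span has bounded successive minima, by Lemma~\ref{L:third} and the bound on $\sigma(\alpha+\beta)$, as in Step 2 of Lemma~\ref{L:fixedM}. So the lattice lies in a fixed compact set. We may therefore multiply the sum by a compactly supported cutoff on $\SL_6(\R)/\Gamma$, and the upper limit of the means is at most the same integral. Thus for both inequalities, \eqref{E:unfold} may be replaced by
\begin{equation}\label{E:mean}
\int_{H(\A)/H(\Q)}\sum_\fs\int_{U(\A)^3}\Psi(y,\sn(h)\fs)\,dy\,dh .
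\end{equation}
The error is $o(R^6)$, since the normalizing factors in $\Psi$ have product $O(R^6)$, by the volume computation in Lemma~\ref{L:fixedM}.

\emph{Step 3: the main term.} The sum over $\fs$ in \eqref{E:mean} is a function of $\sn(h)\in\A^\times/\Q^\times\A^{\times2}$, invariant under $\Z_p^\times$ for $p>Y$. The image of $\sn$ is the norm group of $F$, of index $2$. It does not contain $\Z_p^\times$ if $p$ ramifies in $F$, and there is such a prime $p>Y$. So we may average over all of $\A^\times/\Q^\times\A^{\times2}$. Giving each local square class the mass $\frac12$ gives this group the mass $1$. Hence \eqref{E:mean} is twice the integral of $\Psi$ over all adelic $(y,\fs)$.

It remains to compare measures on the variety \eqref{E:Pv}. The maps $c\mapsto v$ and $f\mapsto f(\theta)$ are linear. So our volume form on the fiber over $M$ is a rational multiple of $dP\,dv/d(\det P(\theta)+b(v,v))$. This form and $dy/dh$ both transform by $\Nm(\det)^3$ under the geometrically transitive action of $\operatorname{Res}_{F/\Q}\GL_3$. They are therefore proportional, and give the same adelic measure. For $p>Y$, the two linear maps are surjective over $\Z_p$, with the standard integral kernels. Counting unimodular bases modulo $p$ then shows that the factor at $p$ is $p^6/|\SO_3(\cO/p)|$. Summing over $U$ gives $2\eta(M)I(M)$.
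\end{proof}

\subsection{Two sieve estimates}

\begin{lemma}\label{L:badM}
The number of $M\in\cW(\Z)$, with $M/R$ in a fixed compact set on which $d\neq0$, such that $p^2\mid d$ for some $p>Y$ is $O(R^6/Y)+o(R^6)$.
\end{lemma}

\begin{proof}
The polynomial $d$ is squarefree, so each $p\leq R^{1/2}$ contributes $O(R^6/p^2)$. The larger primes allow $O(R^{7/2})$ values of $d$. Choosing the middle coefficient of $q$ and using the divisor bound, they allow $O(R^{11/2+\varepsilon})$ forms $q$.

A pencil with $\det M=q$ is a representation of $q$ by the ternary form $\det$ on symmetric matrices. If $n^2$ is the largest square dividing $q$, these representations form $O(nR^\varepsilon)$ orbits under the integral orthogonal group \cite[Proposition 3.4]{ELMV}. By properness, each orbit has $O(1)$ points in our region. The $q$ with $n\leq R^{1/4}$ thus contribute $O(R^{23/4+\varepsilon})$. The others contribute $\ll\sum_{n>R^{1/4}}n^{-5}R^{6+\varepsilon}\ll R^{5+\varepsilon}$.
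\end{proof}

\begin{lemma}\label{L:nonmax}
The generic terms of $\sum_{M\text{ good}}\cN^+(M)$ for which $f$ is not maximal at some $p>Y$ contribute at most $\varepsilon_YX$, where $\varepsilon_Y\to0$ as $Y\to\infty$ for fixed $Z$.
\end{lemma}

\begin{proof}
Let $n=\prod p^e$ be the part prime to $\Sigma$ of the index of the ring of $f$ in $\cO_L$. Then $n>Y$ and $|D_L|\ll X/n^2$. The weights add up to $O(1)$ on an integral orbit of $P$, and to $O(Z^6)$ on an $\SL_3(\Z)$-orbit of $P'$. By Lemma~\ref{L:ep} with $s\leq2e+2$, there are $\ll n^\varepsilon\prod p^{\lfloor(e+1)/6\rfloor}$ choices of unimodular lattices. These determine $\fs$ up to $-1$ and the primes of $\Sigma$.

Fix $L$ and $n$, and count the integral orbits of pencils of non-zero class. The class is unramified outside $\Sigma$ and $n$, so there are $\ll n^\varepsilon|\Sel_\Sigma(L)|$ choices for the quartic field. Outside $\Sigma$, the index of the quartic order divides $n$, and at $\Sigma$ it is bounded. By Nakagawa's theorem (\cite{Na96}, see \cite[Section 3.2]{Bh05}), a maximal quartic order has $O_\varepsilon(p^{\lfloor e/2\rfloor+\varepsilon e})$ suborders of index $p^e$, uniformly. The same bound holds for suborders with a resolvent, by (F3), since a suborder of content $c$ has the form $\Z+c\cO'$ and index $c^3$ in $\cO'$. So there are $\ll n^\varepsilon|\Sel_\Sigma(L)|\prod p^{\lfloor e/2\rfloor}$ orbits.

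We apply this to both $P$ and $P'$. By \eqref{E:second}, the total is
\[
\ll Z^6X\sum_{n>Y}n^{\varepsilon-2}\prod_{p^e\|n}p^{2\lfloor e/2\rfloor+\lfloor(e+1)/6\rfloor},
\]
and the sum is the tail of a convergent series.
\end{proof}

\subsection{Completion of the count}

\begin{proof}[Proof of Proposition~\ref{P:N}]
By Lemma~\ref{L:integral}, we must show $\cN\sim2\prod_wI_w$. We choose $\tau$, then $Y$, then $l$ large, and let $R\to\infty$.

On the set where $p^l\nmid d$ for $p\leq Y$, the function $I(M)/R^6$ is continuous in $M/R\in\cW(\R)$ and in $M\in\prod_{p\le Y}\cW(\Z_p)$. The conditions $p^2\nmid d$ for $p>Y$ are independent of these variables and have density $1+O(1/Y)$. Lemma~\ref{L:badM} allows us to impose all of them. Hence
\begin{equation}\label{E:sumM}
\Big|\sum_{M\text{ good}}\eta(M)I(M)-\prod_wI_w\Big|\leq\varepsilon X
\end{equation}
once $Y$, $l$, and $R$ are large.

For the upper bound, the terms of $\cN$ of skewness greater than $\tau$ contribute $O(Z^6Xe^{-\tau/7})$, by Proposition~\ref{P:skew}. By Lemma~\ref{L:fixedM}, the other terms with a given $M$ contribute $O_{Z,\tau}(C^{\omega(m^*(M))}R^6)$. By Lemma~\ref{L:badM}, the $M$ that are not good form an arbitrarily small proportion when $Y$ and $l$ are large. By \eqref{E:mstar} and the Cauchy-Schwarz inequality, they contribute at most $\varepsilon X$. Proposition~\ref{P:corner} and \eqref{E:sumM} bound the rest by $2\prod_wI_w+O(\varepsilon X)$.

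For the lower bound, we require that each of the following happens at some prime $p\leq Y$ outside $\Sigma$ where $K$ is unramified:
\begin{itemize}
\item Frobenius is a $4$-cycle on $\cB$;
\item Frobenius is a $3$-cycle on $\cB$;
\item $f$ splits, and $\alpha,\beta$ are independent in $H^1(\Q_p,V)$.
\end{itemize}
Each of these conditions accounts for a proportion of $I_p$ that is bounded below independently of $p$. So for large $Y$, the requirement changes \eqref{E:sumM} by at most $\varepsilon X$. It also makes every term generic. By Lemma~\ref{L:ep}, the remaining terms of $\cN^+(M)$ belong to $\cN$, with the same weights, unless $f$ is not maximal at some $p>Y$. Proposition~\ref{P:corner} and Lemma~\ref{L:nonmax} now give $\cN\geq2\prod_wI_w-O(\varepsilon X)$. This proves the proposition, and hence Theorem~\ref{T:count}.
\end{proof}

\end{document}
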